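\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\vac}{|\varnothing\rangle}
\DeclareMathOperator{\ad}{ad}
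\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{AGT relations for principal bundles on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any smooth projective surface $S$ and any simple group $G$ of type ADE, we construct an action of the $W$--algebra of $G$, with modes indexed by $H^*(S)$, on the intersection cohomology of the Uhlenbeck spaces of unobstructed (semi)stable $G$--bundles on $S$. Its central charge is the one predicted by the M5--brane anomaly, and the fundamental class is a Whittaker vector. The action comes from a geometric characterization of the $W$--algebra: its modes generate exactly the local operators on the intersection complexes of families of ideal bundles.
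\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $S$ be a smooth complex projective surface with an ample class $H$. Let $G$ be an adjoint simple group of type ADE, with Lie algebra $\fg$, rank $\ell$, Coxeter number $h$, and basic invariants of degrees $2=d_1\leq\dots\leq d_\ell=h$. The charge of a $G$--bundle $E$ is $c(E)=c_2(\ad E)/2h$. An \textbf{ideal bundle} is a pair $(E,Z)$, where $Z$ is an effective $0$--cycle, and its charge is $c(E)+\deg Z$. We will study the Uhlenbeck spaces:
\begin{equation}\label{eqn:uhl}
\CM_c=\bigsqcup_{k\geq0}\Big\{E\text{ slope semistable},\ H^2(S,\ad E)=0,\ c(E)=c-k\Big\}\times\Sym^kS
\end{equation}
which are topological stacks (Subsection \ref{sub:families}), and their intersection cohomology:
$$
\IH_\CM=\bigoplus_c\IH^*(\CM_c,\BC)
$$
graded so that the fundamental class $1_c$ has degree $0$. Everything below also holds with ``stable'' in place of ``semistable''. In that case the automorphism groups are finite, and one may use the coarse spaces. The vanishing of $H^2$ is automatic if $K_S\cdot H<0$, or if $K_S$ is trivial and $E$ is stable; this is Assumption S of \cite{N1}. On other surfaces, \eqref{eqn:uhl} is the unobstructed part of the Uhlenbeck space.

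\subsection{} The Alday--Gaiotto--Tachikawa correspondence \cite{AGT} predicts that a vertex algebra acts on the cohomology of instanton moduli spaces. Feigin and Gukov \cite{FG} pose the problem of constructing this action for a general four-manifold and a general ADE group. Two cases are well understood.

The first is $G=GL_r$ on a general surface. Here there are the Heisenberg actions of \cite{Ba,Gr,Nak}, the Virasoro and $W$--algebras of \cite{Le,LQW} in rank $1$, and Negu\c t's deformed $W$--algebra action in any rank \cite{N2,N3}, which leads to the AGT relations of \cite{N1}. See \cite{MMSV,Pf} for versions in cohomology. All of these use Hecke correspondences between torsion-free sheaves, which are not available for a group such as $E_8$.

The second is a general ADE group on $\BA^2$, treated by Braverman--Finkelberg--Nakajima \cite{BFN} after \cite{MO,SV} in type A. Their operators are defined by localization for a torus which moves the framing and the plane. The spaces \eqref{eqn:uhl} have no such symmetry. In the present paper, the group and the surface are both general.

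\subsection{} Let $R=\BC[\e_1+\e_2,\e_1\e_2]$, and let $\CW$ be the algebra of modes of the principal $W$--algebra of $\fg$ at level $-h-\e_2/\e_1$, in its integral form over $R$ (see Subsection \ref{sub:bfn}). It is generated by modes $W^{(i)}_n$ of \textbf{index} $n\in\BZ$ and \textbf{degree} $d_i$, and $L_n=W^{(1)}_n$ are the Virasoro modes. All commutators in $\CW$ are divisible by $\e_1\e_2$, and we set:
$$
\{u,v\}=\frac{uv-vu}{\e_1\e_2}\in\CW
$$
We let $R$ act on $H^*(S)$ by sending $\e_1,\e_2$ to the Chern roots of the tangent bundle. The notion of action in the following Theorem is that of \cite[Section 2]{N1}.

\begin{theorem}\label{thm:main}
Any $u\in\CW$ of index $n$ and degree $d$ canonically defines operators:
$$
u:\IH^k(\CM_c)\longrightarrow\IH^{k+2(d-nh)}(\CM_{c-n}\times S)
$$
They depend $R$--linearly on $u$, the unit acts by pull-back, and:
\begin{align}
uv&=(u\circ v)\big|_\Delta&&\text{as maps }\IH_\CM\to\IH_{\CM\times S}\label{eqn:product}\\
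u\circ v-v\circ u&=\Delta_*\{u,v\}&&\text{as maps }\IH_\CM\to\IH_{\CM\times S\times S}\label{eqn:commutator}
\end{align}
In both compositions, $u$ uses the first copy of $S$ and $v$ uses the second.
\end{theorem}

For $\gamma\in H^*(S)$, let $u(\gamma)=\int_S\gamma\cdot u$, which is an endomorphism of $\IH_\CM$. Then \eqref{eqn:commutator} says that the supercommutator $[u(\gamma),v(\gamma')]$ equals $\{u,v\}(\gamma\gamma')$.

\begin{corollary}\label{cor:main}
\emph{(a)} The operators $L_n(1)$ generate a Virasoro algebra of central charge:
\begin{equation}\label{eqn:central}
\mathbf c=\ell\,\chi_{\mathrm{top}}(S)+h\dim\fg\cdot K_S^2
\end{equation}
and $L_0(1)-\mathbf c/24$ acts on $\IH^*(\CM_c)$ by the scalar $c-\ell\,\chi_{\mathrm{top}}(S)/24$.

\emph{(b)} The fundamental classes form a Whittaker vector. After rescaling $W^{(\ell)}$:
$$
W^{(i)}_n(\gamma)\,1_c=\delta_{i,\ell}\,\delta_{n,1}\Big(\int_S\gamma\Big)1_{c-1}\qquad\text{for all }n>0
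$$

\emph{(c)} If $K_S^2>0$, then $\IH_\CM$ is free over the enveloping algebra of the $L_{-n}(1)$, $n>0$. In particular, $\IH^k(\CM_c)$ embeds in $\IH^{k+2h}(\CM_{c+1})$ for all $k$ and $c$.
\end{corollary}

The number \eqref{eqn:central} is the central charge obtained in physics from the anomaly polynomial of M5--branes \cite{ABT}. For $\fg=\mathfrak{sl}_2$ it is the value $13\chi+18\sigma$ of \cite{FG}, where $\sigma$ is the signature. Part (b) is the AGT relation for pure gauge theory on $S$.

\subsection{} We obtain Theorem \ref{thm:main} by classifying operators which make sense on all surfaces at once. Consider a family of ideal bundles over a base $Y$, with a marked point $x$ on the surface. For a suitable class of families, the locus $\{Z\geq jx\}\subset Y$ carries an intersection complex $F_j$. A \textbf{local operator} is a system of derived morphisms $F_j\to F_{j+n}$, one for each family, which commutes with base change and ignores the points of $Z$ other than $x$ (Definition \ref{def:local}). In particular, it acts on the equivariant intersection cohomology of the Uhlenbeck spaces of $\BA^2$, and so can be compared with the operators of \cite{BFN}.

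\begin{theorem}\label{thm:local}
Let $j,j+n\geq0$. The comparison on $\BA^2$ gives a bijection between the local operators $F_j\to F_{j+n}$ of cohomological degree $2(d-nh)$ and the elements of $\CW$ of index $n$ and degree $d$. There are no non-zero local operators of odd degree.
\end{theorem}

In Section \ref{sec:uhl} we show that $\CM_c$ is locally modeled on the Uhlenbeck spaces of $\BA^2$. In Section \ref{sec:nat} we build local operators one singularity type at a time. The argument is analogous to the method of restriction equations for Thom polynomials \cite{Ri}, and it uses the singular functor of \cite{MV}. In Section \ref{sec:verma} we identify these operators with $\CW$ by localizing at subtori of codimension one, in the manner of \cite{GKM,BFN}. Section \ref{sec:comm} returns to the surface $S$.

The algebra envisaged in \cite{FG} should also contain operators which modify bundles along curves. We do not construct these, nor do we treat $K$--theory.

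\section{The Uhlenbeck space}\label{sec:uhl}

\subsection{}\label{sub:families} Let $Y$ be a metrizable space. A family of surfaces $X\to Y$ is glued from products of open subsets of $Y$ and $\BC^2$ by continuous maps which are holomorphic along the fibers. Bundles on $X$ and their morphisms are understood in the same sense. The following is the holomorphic form of Uhlenbeck convergence \cite[Section 4.4]{DK}.

\begin{definition}
A \textbf{family of ideal bundles} on $X\to Y$ consists of effective $0$--cycles $Z_t$ on $X_t$, whose supports form a closed subset $|Z|\subset X$ proper over $Y$, and a $G$--bundle $E$ on $X\setminus|Z|$ such that each $E_t$ extends to $X_t$. We require conservation of charge: if the boundary of a coordinate ball $B$ misses $Z_{t_0}$, then:
$$
c(E_t|_B)+\deg(Z_t|_B)
$$
is constant near $t_0$. The first term is computed relative to a topological trivialization on $\partial B$ which is continuous in $t$.
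\end{definition}

Families on $S\times Y$ define the stack $\CM_c$. The conditions in \eqref{eqn:uhl} are open in families. For (semi)stability, restrict to a curve of high degree missing $Z_{t_0}$ and apply the Mehta--Ramanathan theorem to $\ad E$. The vanishing of $H^2$ means that $\ad E\otimes K_S$ has no sections on the complement of small balls around $Z_{t_0}$, and this is open by the estimate \eqref{eqn:estimate} below. By Bogomolov's inequality, $\deg Z\leq c$ on $\CM_c$.

\subsection{} Let $\CU^m$ be the Uhlenbeck space of \cite{BFG}. Its points are the ideal bundles of charge $m$ on $\BP^2$ which are framed along the line at infinity $l_\infty$ and have $Z\subset\BA^2$. As usual, one may equivalently use $\BP^1\times\BP^1$, with coordinates $(z,w)$ and a framing along $\{z=\infty\}\cup\{w=\infty\}$. The space $\CU^m$ is an affine cone of dimension $2hm$ with an action of:
$$
\Gamma=G\times GL_2
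$$
Its vertex $0$ is the trivial bundle with the cycle $m\cdot0$. For $m>0$, translations split it as $\CU^m=\CU^m_\circ\times\BA^2$, where $\CU^m_\circ$ is the centered Uhlenbeck space.

\begin{lemma}\label{lem:represents}
The space $\CU^m$ represents families of framed ideal bundles of charge $m$.
\end{lemma}

\begin{proof}
Take two framed families of vector bundles, a sequence $t_k\to t$, and homomorphisms between the fibers over $t_k$ which are given by a fixed matrix on $l_\infty$. We claim that these converge, away from the two cycles, to a homomorphism over $t$. Near $l_\infty$ they are constant in the trivializations along nearby lines. Any other point off the cycles lies on a disc which misses the cycles and has its boundary near $l_\infty$. Both families are trivial near this disc, so Cauchy's formula proves the claim.

The adjoint representation embeds $\CU^m$ as a closed subset of an ADHM quotient \cite{BFG}. The ADHM monad gives a family of vector bundles off the cycle, and its charge is conserved because it is the relative Chern number of the monad \cite[Section 3.4]{DK}. The Lie bracket is continuous by the claim. Thus $\CU^m$ carries a family.

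Conversely, given a family and $t_k\to t$, suppose that the corresponding points of $\CU^m$ converge to $(E',Z')$. The claim gives $E'\cong E_t$, and then conservation of charge gives $Z'=Z_t$. If instead these points were unbounded, we could rescale a subsequence by factors tending to zero so that it converges to a point other than the vertex. But the rescaled bundles form a family whose limit is the trivial bundle with the cycle $m\cdot0$, which contradicts what we just proved. So the classifying map is continuous. By the claim, the family is pulled back along it.
\end{proof}

\subsection{} In the next statement, either $S$ is our surface and $\fg_E=\ad E$, or $S=\BP^2$, all bundles are framed and $\fg_E=\ad E(-l_\infty)$. The proof is a holomorphic version of the excision principle of gauge theory \cite[Chapter 7]{DK}.

\begin{proposition}\label{prop:slice}
Let $(E,\sum m_ix_i)$ be an ideal bundle with $H^2(\fg_E)=0$, where the $x_i$ are distinct and $m_i\geq0$. It is the central fiber of a family over a neighborhood:
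$$
0\in V\subset H^1(\fg_E)\times\prod_i\CU^{m_i}
$$
whose restriction to a ball around $x_i$ is pulled back from $\CU^{m_i}$. The map from $V$ to the stack of ideal bundles is locally a projection with fiber $H^0(\fg_E)$. In the framed case it is therefore a local homeomorphism.

The construction commutes with adding points near the $x_i$. It can be made equivariant for a compact torus of symmetries fixing the $x_i$, and it then intertwines the local actions of the complexification of the subtorus which acts trivially on $S$.
\end{proposition}

\begin{proof}
Choose coordinates and trivialize $E$ near the $x_i$, and let $B_1\Subset B_2$ be unions of small balls centered at these points. Let $S'$ be a disjoint union of copies of $\BP^2$, one for each $i$, with the trivial framed bundle. We identify neighborhoods of $\overline B_2$ in $S$ and $S'$. Fix $k\geq4$, and let $\fL$ be the completion of the Dolbeault complex of $\fg_E$ on $S\setminus B_1$ in the Sobolev graph norm $\|b\|_k+\|\db b\|_k$. Define $\fL'$ in the same way on $S'$, and let $\fL''\subset\fL\times\fL'$ consist of the pairs which agree on $B_2\setminus B_1$. These are Hilbert dg Lie algebras. Using a cut-off function, we get exact sequences:
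$$
0\to\fI\to\fL''\to\fL'\to0,\qquad0\to\fI'\to\fL''\to\fL\to0
$$
where $\fI$ and $\fI'$ consist of the forms on $S$ and $S'$ which vanish on $B_2$.

\emph{Step 1: cohomology.} The boundary of $S\setminus B_1$ is strictly pseudoconcave, so sections satisfy $\|\xi\|_{1/2}\leq C(\|\db\xi\|_0+\|\xi\|_0)$ by \cite[Section III.2]{FK}. Applying this to coordinate derivatives gives:
\begin{equation}\label{eqn:estimate}
\|\xi\|_k\leq C\big(\|\db\xi\|_k+\|\xi\|_0\big)
\end{equation}
Hence the differential in degree $0$ has closed image in $\fL,\fL',\fL''$. By Hartogs' theorem, $H^0(\fL)=H^0(\fg_E)$ and $H^0(\fL')=H^0(\fL'')=0$. Extending forms over $B_1$ shows that $H^2(\fL)=H^2(\fL')=0$.

Next, let $\psi\in\fI^2$. Solve $\db b=\psi$ on $S$ with $b\in L^2_{k+1}$. On $B_2$ we have $b=\db\xi$ with $\xi\in L^2_{k+1}(B_2)$, by Kohn's theorem \cite{FK}. Extend $\xi$ to $S$. Then $b-\db\xi$ lies in $\fI^1$ and has differential $\psi$. Thus $H^2(\fI)=0$, and likewise $H^2(\fI')=0$. It follows that $H^2(\fL'')=0$, and that $H^1(\fL'')$ surjects onto $H^1(\fL)$ and onto $H^1(\fL')$. Call the kernels $J$ and $J'$. So $J$ is the image of $H^1(\fI')$, and $J'=H^1(\fI)$.

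The map $H^1(\fI)\to H^1(\fg_E)$ is onto. Its kernel consists of the classes of $\db\xi$, with $\xi$ holomorphic on $B_2$ and supported near $\overline B_2$. The same forms exhaust $H^1(\fI')$, because $H^1(\BP^2,\mathcal O(-1))=0$. Since $(\db\xi,\db\xi)$ is exact in $\fL''$, we conclude that:
\begin{equation}\label{eqn:kernels}
J\subset J'\qquad\text{and}\qquad J'/J=H^1(\fg_E)
\end{equation}

\emph{Step 2: Kuranishi spaces.} As $H^2(\fL)=0$, the small solutions of $\db b+\frac12[b,b]=0$ form a complex Hilbert manifold. Let $\CK$ be its intersection with the orthogonal complement of $\db\fL^0$. By the implicit function theorem, the gauge action is a submersion from $\fL^0\times\CK$ to the manifold of solutions near $0$, with fiber $H^0(\fg_E)$. Define $\CK'$ and $\CK''$ similarly. Gauge fixing gives holomorphic submersions $\CK\leftarrow\CK''\to\CK'$, whose differentials have kernels $J$ and $J'$. Restricting them to a submanifold transversal to $J$ and using \eqref{eqn:kernels}, we obtain an isomorphism of germs:
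\begin{equation}\label{eqn:kuranishi}
\CK\cong\CK'\times H^1(\fg_E)
\end{equation}
together with a holomorphic family of gauge equivalences on $B_2\setminus B_1$ between the corresponding holomorphic structures.

\emph{Step 3: ideal bundles.} Let $\CN$ be the functor of families on $S$ with $|Z|\subset B_1$, equipped with a continuous family of isomorphisms, of class $\fL^0$, from $E_t|_{S\setminus B_1}$ to members of $\CK$. By Step 2, the forgetful map from $\CN$ to the stack of ideal bundles is locally a projection with fiber $H^0(\fg_E)$. The analogous functor $\CN'$ on $S'$ is locally isomorphic to $\prod\CU^{m_i}$ near the vertex, by Lemma \ref{lem:represents}. We may keep an ideal bundle on $B_2$ and exchange its exterior by means of \eqref{eqn:kuranishi}. This operation is invertible, and it preserves families by the integrability theorem with parameters \cite[Section 2.2]{DK}. So $\CN\cong\CN'\times H^1(\fg_E)$, as required.

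The cycle plays no role in the construction. For equivariance, use invariant coordinates, trivializations and Hilbert norms. The last assertion holds because the maps in Step 2 are holomorphic.
\end{proof}

\section{Local operators}\label{sec:nat}

\subsection{}\label{sub:models} We now equip families with at most two marked sections $x,x':Y\to X$. In one proof we also use a \textbf{coloring}, which is a decomposition of $X$ into two disjoint open subsets. Everything up to Proposition \ref{prop:nat} applies to each kind of decoration.

The \textbf{special points} of $X_t$ are the marked points and the points of $Z_t$. Each has a label, which records its multiplicity $m$ in $Z_t$, the marks at it, and its color. The \textbf{type} of $t$ is the multiset of labels. To a label we associate the universal family on $\BA^2$ over:
\begin{itemize}
\item $\CU^m_\circ$, if there is no mark;
\item $\CU^m$, if there is one mark, which is placed at the origin;
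\item $\CU^m\times\BA^2$, if there are two marks, with $x=0$ and $x'$ the second coordinate.
\end{itemize}
The \textbf{model} $Q_s$ of a type $s$ is the product of these spaces over the labels of $s$, with the disjoint union of their families. Let $\Gamma_s$ be the product of one copy of $\Gamma$ for each label, extended by the permutations of equal labels. It acts on the model. The vertex $0\in Q_s$ is the only point of type $s$, and the only fixed point of a maximal torus $\BT_s\subset\Gamma_s$.

A \textbf{morphism} of families is a continuous map $f:Y'\to Y$, together with a germ along the special points of an isomorphism between the family over $Y'$ and the pull-back of the family over $Y$. A \textbf{chart} at a point of type $s$ is a morphism from a neighborhood of this point to $Q_s$. We call a family \textbf{regular} if every point has a chart whose underlying map is a projection $V\times\Pi\to V$, where $V\subset Q_s$ is open and $\Pi$ is a locally compact polyhedron.

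By Proposition \ref{prop:slice}, the models are regular, and so are the atlases of $\CM_c$, $\CM_c\times S$ and $\CM_c\times S\times S$. Forgetting a mark or discarding a color preserves regularity.

Write $s'\leq s$ if $s'$ occurs in $Q_s$. If $s'<s$, then $s'$ has a smaller value of $\deg Z$, or the same value and more special points. Thus $\leq$ is a partial order, in which each type has finitely many predecessors.

\subsection{} Let $t_0$ be a point of type $s$ in a regular family. A chart at $t_0$ matches the special points with the factors of $Q_s$, and trivializes $TX_{t_0}$ and $E_{t_0}$ at each of them. We call such a datum a \textbf{frame}. The frames form a $\Gamma_s$--torsor $\mathrm{Fr}$. Let $\mathrm{Ch}$ be the simplicial set whose $n$--simplices are the germs along $t_0\times\Delta^n$ of morphisms $Y\times\Delta^n\to Q_s$.

\begin{lemma}\label{lem:charts}
The map $\mathrm{Ch}\to\Sing(\mathrm{Fr})$ is a trivial Kan fibration.
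\end{lemma}

\begin{proof}
We must extend charts from $\partial\Delta^n$ to $\Delta^n$ with prescribed frames. Acting by $\Gamma_s$, we may assume that the frame is constant. We treat one special point at a time.

Let $r>0$ be small. For $t$ close to $t_0$, a chart provides coordinates $\phi=(z,w)$ and a trivialization $\tau$ of $E_t$ where $|w|>r/4$. Namely, $\tau$ is the trivialization along the lines $w=\text{const}$ of $\BP^1\times\BP^1$ which agrees with the framing. At $t=t_0$ it extends holomorphically over the special point.

Conversely, take any pair $(\phi,\tau)$ with this extension property. Use $\tau$ to glue $E_t$ on $\{|z|,|w|<2r\}$ to the trivial bundle on $\{|z|<2r,\ |w|>r/2\}$. The result is trivial at $t_0$. So for $t$ near $t_0$ it is trivial on the lines $z=\text{const}$ with $r/2\leq|z|\leq r$, and the framing at $w=\infty$ trivializes it there canonically. Keep the part over $|z|<r$ and attach the trivial bundle over $|z|>r/2$. By Lemma \ref{lem:represents}, this framed family gives a chart, once we translate it into $\CU^m_\circ$ if the point is unmarked. If $(\phi,\tau)$ came from a chart, we recover that chart.

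Now choose one chart $(\phi_*,\tau_*)$ with the given frame. At $t=t_0$ and for $\sigma\in\partial\Delta^n$, the coordinates $\phi_\sigma$ and $\phi_*$ have the same $1$--jet, and $\tau_*^{-1}\tau_\sigma$ is holomorphic with value $1$ at the special point. Hence for small $r$, and then for $t$ near $t_0$, these data are as close as we wish on the regions used above. Extend $\phi_\sigma-\phi_*$ and $\log(\tau_*^{-1}\tau_\sigma)$ conically over $\Delta^n$, with value $0$ at the barycenter, and apply the preceding construction.
\end{proof}

\subsection{} Let $F$ be the intersection complex of a model, shifted so that it is the constant sheaf in degree $0$ on the locus $\{Z=0\}$. By Proposition \ref{prop:slice}, its cohomology sheaves are locally constant on the locus of each type.

Consider the complexes $f^*F$ for the charts $f$ of a regular family. By Lemma \ref{lem:charts}, two charts at $t_0$ are joined by a path of charts, up to a permutation of factors. Along this path each point keeps its type, so the two pull-backs are isomorphic near $t_0$. By Proposition \ref{prop:slice}, they also agree with the pull-backs along charts at nearby points. Taking $f$ to be a projection, we see that $f^*F$ has no negative self-extensions, and that its endomorphisms are determined by their restrictions to $\{Z=0\}$. So these complexes glue to a complex $F$ on $Y$, which commutes with pull-back along morphisms, and all choices involved are contractible. On $\CM_c$, it is the intersection complex.

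The closed subset $Y_j=\{Z\geq jx\}$ carries a regular family with cycle $Z-jx$. In the model, this is the inclusion $\CU^{m-j}\subset\CU^m$. Let $F_j$ be the push-forward to $Y$ of the complex $F$ of $Y_j$. With two marks, define $F_{j,j'}$ in the same way from $\{Z\geq jx+j'x'\}$.

\subsection{} Let $\Sigma$ be a finite set of types which is closed under taking predecessors, and let $\CV_\Sigma$ be the category of regular families all of whose types lie in $\Sigma$. The complexes just defined are objects of the limit $\lim_{Y\in\CV_\Sigma}D(Y)$ of derived $\infty$--categories of sheaves. For two of them, $F'$ and $F''$, we write $\Ext_\Sigma(F',F'')$ for the graded morphisms in this limit. A \textbf{natural operator} is a compatible system of homogeneous elements of these groups, for all $\Sigma$.

By evaluating on simplicial families, a natural operator gives morphisms on stacks such as $\CM_c\times S$, and equivariant morphisms on equivariant families. Let $\mathsf W_s$ be the Weyl group of $\Gamma_s$, including the permutations.

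\begin{proposition}\label{prop:nat}
The group $\Ext_\Sigma(F',F'')$ lies in even degrees. If $s\in\Sigma$ is maximal, the restriction to $\Ext_{\Sigma\setminus s}(F',F'')$ is surjective, with kernel:
\begin{equation}\label{eqn:kernel}
\Hom_{H^*(B\BT_s)}\Big(H^*_{\BT_s}(Q_s,F'),\ H^*_{\BT_s,c}(Q_s,F'')\Big)^{\mathsf W_s}
\end{equation}
This kernel acts on the cohomology of $Q_s$ through the map $H^*_c\to H^*$. Moreover:
\begin{enumerate}
\item a lift of an element of $\Ext_{\Sigma\setminus s}$ may be chosen to induce on $Q_s$ any $\Gamma_s$--equivariant extension of the given morphism on $Q_s\setminus0$;
\item an element of $\Ext_\Sigma$ is determined by its action on the torus equivariant cohomology of the models.
\end{enumerate}
\end{proposition}

\begin{proof}
For $Y\in\CV_\Sigma$, the locus of type $s$ is a closed subset $i:Y^s\hookrightarrow Y$. The functor $Y\mapsto Y\setminus Y^s$ is right adjoint to the inclusion $\CV_{\Sigma\setminus s}\subset\CV_\Sigma$. Therefore, at the level of complexes, the fiber of the restriction map is the limit over $\CV_\Sigma$ of:
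$$
\Psi(Y)=\RHom_Y(i_*i^*F',F'')
$$
Give $\CV_\Sigma$ the topology whose covers are the collections of open subsets of $Y$ which cover $Y^s$. Then $\Psi$ is a sheaf. It is uniformly bounded below, so it satisfies hyperdescent. Also $\Psi(Y\times\Delta^n)=\Psi(Y)$. Extend $\Psi$ to simplicial presheaves by sending colimits to limits, so that the fiber we want is $\Psi(\mathrm{pt})$. The extension inverts stalkwise weak equivalences. It also inverts the maps $P\to\Sing P$, where $(\Sing P)(Y)=P(Y\times\Delta^\bullet)$, as in \cite[Section 2.3]{MV}.

Let $P$ be represented by the bar construction $\Gamma_s^\bullet\times Q_s$. The stalk of $\Sing P$ at $t_0\in Y^s$ is the homotopy quotient of $\mathrm{Ch}$ by the simplicial group of germs of maps $Y\times\Delta^\bullet\to\Gamma_s$. This group is equivalent to $\Sing\Gamma_s$, so the stalk is contractible by Lemma \ref{lem:charts}. Hence $\Psi(\mathrm{pt})=\Psi(P)$. This is the $\Gamma_s$--equivariant $\RHom$ from the stalk of $F'$ to the costalk of $F''$ at the vertex of $Q_s$.

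The stalk and the costalk lie in even degrees \cite[Theorem 7.10]{BFG}. As $Q_s$ is a cone, they compute its cohomology and its compactly supported cohomology. Thus the equivariant groups are free modules, and the cohomology of $\Psi(P)$ is \eqref{eqn:kernel}. Evenness and surjectivity follow by induction on $\Sigma$.

Statement (1) holds because two equivariant extensions to $Q_s$ differ by an element of \eqref{eqn:kernel}. Statement (2) follows by induction, since the map $H^*_{\BT_s,c}\to H^*_{\BT_s}$ is injective by the localization theorem.
\end{proof}

\begin{definition}\label{def:local}
Consider families with one mark, so that the models are the products $\CU^m\times\prod\CU_\circ^{m_i}$. A natural operator $\omega:F_j\to F_{j+n}$ is \textbf{local} if it acts on the equivariant cohomology of each model as $\omega_m\otimes1$, where $\omega_m$ is its action for $\CU^m$. The same definition applies to elements of $\Ext_\Sigma$.
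\end{definition}

\begin{lemma}\label{lem:extend}
Every local element $\omega\in\Ext_\Sigma(F_j,F_{j+n})$ extends to a local operator.
\end{lemma}

\begin{proof}
Add one type $s$ at a time. If $Q_s=\CU^m$, then every lift is local. Otherwise $Q_s=\CU^m\times\prod\CU^{m_i}_\circ$ with at least one unmarked factor, and all types of $\CU^m$ lie in $\Sigma$.

Consider colored families, with $x$ of the first color, whose uncolored types lie in $\Sigma$. For these, $F_j$ is the tensor product of $F_j$ for the first color and $F$ for the second. We may apply $\omega$ after forgetting the coloring, or we may apply $\omega$ to the first color and tensor with the identity. The results agree on the cohomology of the models because $\omega$ is local. So they are equal, by Proposition \ref{prop:nat}(2) for colored families.

In particular, $\omega$ induces on $Q_s\setminus0$ the restriction of the equivariant morphism $\omega|_{\CU^m}\boxtimes\mathrm{id}$. Proposition \ref{prop:nat}(1) now provides a local lift.
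\end{proof}

\section{The Verma module}\label{sec:verma}

\subsection{}\label{sub:bfn} Let $T\subset G$ be a maximal torus, and identify $\fh=\mathrm{Lie}\,T$ with its dual so that the roots have square $2$. Put $\BT=T\times(\BC^*)^2$ and:
$$
A=H^*(B\BT)=\BC[a,\e_1,\e_2],\qquad a\in\fh,\qquad\e=\e_1+\e_2
$$
Consider the free $A$--modules:
$$
M=\bigoplus_mH^*_{\BT,c}(\CU^m,F)\ \subset\ M^\vee=\bigoplus_mH^*_\BT(\CU^m,F)
$$
We call $m$ the level, and write $M_m$ and $M_m^\vee$ for the summands. A class in $H^k$ at level $m$ is given the degree $k/2-hm$. We will use the following results of \cite{BFN}.

\smallskip
\textbf{(A)} (\cite[Sections 4 and 6]{BFN}) For a standard Levi subgroup $L$, let $\Phi_L$ be hyperbolic restriction for a dominant cocharacter with centralizer $L$. It is $!$--restriction to the attracting set followed by $*$--restriction to the fixed locus. These functors are transitive, and $\Phi_LF[2hm]$ is a semisimple perverse sheaf, with free equivariant cohomology.

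For $L=T$, the fixed locus is $\Sym^m\BA^2$. Factorization, which is restriction to disjoint open subsets of the $z$--line, identifies $\bigoplus_m\Phi_TF[2hm]$ with the symmetric algebra on the sheaves $\fh\otimes\BC_{\BA^2}[2]$ supported on the small diagonals of $\Sym^k\BA^2$, $k\geq1$. Its equivariant cohomology, with and without compact support, is therefore:
$$
N=A[\e_1\e_2\,p_k(\xi)]\ \subset\ N^\vee=A[p_k(\xi)]\qquad(k\geq1,\ \xi\in\fh)
$$
where $p_k(\xi)$ has degree $-1$. The natural maps give inclusions $M\subset N\subset N^\vee\subset M^\vee$.

\smallskip
\textbf{(B)} (\cite[Appendix B]{BFN}) The Heisenberg algebra acts on $N$ and $N^\vee$. Here $P_{-k}(\xi)=\e_1\e_2\,p_k(\xi)$, $P_0(\xi)=(a,\xi)$, and the $P_k(\xi)$ with $k>0$ are derivations satisfying:
$$
[P_k(\xi),P_{k'}(\eta)]=-k\,\delta_{k+k',0}\,\e_1\e_2(\xi,\eta)
$$
For an orthonormal basis $\xi_i$ of $\fh$ and the Weyl vector $\rho$, set:
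\begin{equation}\label{eqn:virasoro}
L_n=-\frac12\sum_{i,k}{:}P_k(\xi_i)P_{n-k}(\xi_i){:}-n\e P_n(\rho)+\frac{\delta_{n,0}}2\e^2(\rho,\rho)
\end{equation}
For a simple root $\alpha$, the decomposition $\fh=\BC\alpha\oplus\alpha^\perp$ gives $L_n=L_n^\alpha+L_n^\perp$. The integral $W$--algebra is the intersection, over the simple roots $\alpha$, of the vertex algebras over $\BC[\e_1,\e_2]$ generated by $L^\alpha$ and $P(\alpha^\perp)$. It is freely generated by fields $W^{(1)}=L,\dots,W^{(\ell)}$ of degrees $d_i$, which reduce modulo $\e_1,\e_2$ to the basic invariants of $P$.

\smallskip
\textbf{(C)} (\cite[Sections 6 and 8]{BFN}) The modes $W^{(i)}_n$ preserve $M$ and $M^\vee$ and commute with the Weyl group of $G$. The ordered monomials in the negative modes, applied to the vacuum $\vac\in M_0$, form an $A$--basis of $M$. The lattice $M^\vee$ is dual to $M|_{a\mapsto-a}$, for the pairing in which $P_k$ is adjoint to $-P_{-k}$. In particular, the ordered monomials of index $m$ in the positive modes form a basis of $\Hom_A(M_m^\vee,A)$.

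\smallskip
The description in (B) shows that commutators are divisible by $\e_1\e_2$ inside the $W$--algebra. It is also symmetric in $\e_1$ and $\e_2$, so we may average the generators to make them symmetric. They then commute with the whole Weyl group $\mathsf W$ of $\Gamma$, since (A) is $GL_2$--equivariant. We let $\CW$ be the algebra of operators spanned by the possibly infinite $R$--linear combinations, of fixed index and degree, of the monomials:
\begin{equation}\label{eqn:monomials}
(\text{negative modes})\cdot(\text{zero modes})\cdot(\text{positive modes})
\end{equation}
The subtori $\e_1=0$ and $\e_2=0$ contain $T$, so the localization theorem gives:
\begin{equation}\label{eqn:epsilon}
M_\fp=N_\fp\quad\text{and}\quad M^\vee_\fp=N^\vee_\fp\qquad\text{for }\fp=(\e_1),(\e_2)
\end{equation}

\subsection{} A local operator $F_j\to F_{j+n}$ is a morphism of complexes on each $\CU^m$. So it acts compatibly on $M,N,N^\vee,M^\vee$, lowering the level by $n$. By Proposition \ref{prop:nat}(2), it is determined by this action. We first constrain it by testing on a partial compactification of the plane.

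\begin{lemma}\label{lem:heisenberg}
A local operator $\omega$ is a sum of normally ordered monomials in the $P_k(\xi)$, $k\neq0$, with coefficients in $A$.
\end{lemma}

\begin{proof}
Like any $A$--linear operator on $N^\vee$, it has a unique expansion $\omega=\sum c_{\lambda\mu}p^\lambda\partial_p^\mu$ with $c_{\lambda\mu}\in A$. Write $|\lambda|$ for the number of factors of $p^\lambda$. By symmetry, it is enough to show that $\e_1^{|\lambda|}$ divides $c_{\lambda\mu}$.

Consider the ideal bundles on $\BP^1\times\BP^1$ which are framed along $\{w=\infty\}$, have $Z\subset\BP^1\times\BA^1$, and are trivial on some line $z=\text{const}$. Their moduli space is covered by copies of $\CU^m$, one for each line which is trivial and misses $Z$. With the mark $x=(0,0)$, this is a regular $\BT$--equivariant family. Factorization makes no reference to the line $z=\infty$, and $\BP^1\times\BA^1$ is simply connected. So the description in (A) persists, and the total equivariant cohomology of $\Phi_TF$ is:
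$$
\Lambda=\Sym_A\Big(\bigoplus_{k\geq1}\fh\otimes H^*_\BT(\BP^1\times\BA^1)\Big)
$$
The $\BT$--fixed points of $\Sym^m(\BP^1\times\BA^1)$ are the cycles supported at $(0,0)$ and $(\infty,0)$. Factorization gives equivariant charts there. Restriction to these points embeds $\Lambda$ in $A[p,p']$, where the variables $p'$ belong to $(\infty,0)$. The basis of $H^*_\BT(\BP^1\times\BA^1)$ formed by $1$ and the class of $\{z=0\}$ restricts to $(1,1)$ and $(\e_1,0)$. Hence:
$$
\Lambda=A[y,y'],\qquad y=\e_1p,\qquad y'=p+p'
$$
The operator $\omega$ preserves $\Lambda$. By locality, it acts on $A[p,p']$ as:
$$
\omega\otimes1=\sum c_{\lambda\mu}\,\e_1^{-|\lambda|}\,y^\lambda(\partial_{y'}+\e_1\partial_y)^\mu
$$
Subtract the terms whose coefficients lie in $A$. If any term remains, choose one with $|\mu|$ minimal. Applying the remainder to $(y')^\mu$ then gives an element outside $\Lambda$, which is a contradiction.
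\end{proof}

\begin{lemma}\label{lem:virasoro}
For every $n\neq0$, the operator $L_n$ is local.
\end{lemma}

\begin{proof}
Let $n>0$. By Proposition \ref{prop:nat} and Lemma \ref{lem:extend}, there is a local operator $\omega$ of degree $2$ with $\omega\vac=L_{-n}\vac$. The difference $D=\omega-L_{-n}$ has degree $2$ and kills $\vac$. So Lemma \ref{lem:heisenberg} gives constant matrices $C_k\in\mathrm{End}(\fh)$ such that:
\begin{equation}\label{eqn:difference}
D=\sum_{k>0}\sum_iP_{-n-k}(C_k\xi_i)P_k(\xi_i)
\end{equation}
We claim that an operator of this form which preserves $M$ is zero. Otherwise, take the smallest $k$ with $C_k\neq0$. By \eqref{eqn:virasoro}:
$$
DL_{-k}\vac=k\,\e_1\e_2\,v,\qquad\text{where}\quad v=P_{-n-k}\big(C_k(a-k\e\rho)\big)\vac\neq0
$$
Thus $v\in N$ and $\e_1\e_2v\in M$. By \eqref{eqn:epsilon}, $v$ lies in $M_\fp$ for every prime $\fp$ of height one, so $v\in M$. It has degree $2$, so by (C) it is a multiple of $L_{-n-k}\vac$. But the latter has a non-zero term quadratic in the $P$'s, because $n+k\geq2$. This contradiction proves the claim.

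For $L_n$, choose a local operator $\omega$ of degree $2$ which agrees with $L_n$ on $M^\vee_n$. Then $\omega-L_n$ preserves $M^\vee$. Its adjoint has the form \eqref{eqn:difference} and preserves $M$ by (C), so it vanishes.
\end{proof}

\subsection{} The remaining constraints come from bundles with a large stabilizer. Restricting to such a bundle gives a map between dual Verma modules with different highest weights.

\begin{lemma}\label{lem:specialization}
Let $\fp\neq(\e_1),(\e_2)$ be a prime of $A$ of height one such that $M_\fp\neq M_\fp^\vee$, and let $\kappa$ be its residue field. There are an integer $e>0$, a ring homomorphism $\theta^*:A\to\kappa$ and $A_\fp$--linear maps:
$$
\psi:(M^\vee_m)_\fp\longrightarrow M^\vee_{m-e}\otimes_{A,\theta^*}\kappa
$$
with kernel $(M_m)_\fp$, which commute with all local operators and with $\CW$.
\end{lemma}

\begin{proof}
\emph{Step 1: the fixed locus.} By the localization theorem, $\fp$ is the ideal of a subtorus $\BT'\subset\BT$ of codimension one which fixes a point of some $\CU^m\setminus0$. As $\e_1,\e_2\notin\fp$, the cycle of any $\BT'$--fixed point is supported at the origin.

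A framed bundle $E$ on $\BP^1\times\BP^1$ has canonical trivializations near $z=\infty$ and near $w=\infty$. They differ by:
$$
\exp\Big(\sum_{r,r'\geq1}\xi_{r,r'}z^{-r}w^{-r'}\Big),\qquad\xi_{r,r'}\in\fg
$$
and this function determines $E$, by Hartogs' theorem. The components of $\xi_{r,r'}$ have $\BT$--weights $\beta+r\e_1+r'\e_2$, where $\beta$ is a root or zero. If $E$ is fixed by $\BT'$, the weights of all its non-zero components lie in $\fp$, so they are proportional. If they have $\beta=0$, then $E$ reduces to $T$ and is trivial. Otherwise only one triple $(\beta,r,r')$ can occur.

Thus the non-trivial $\BT'$--fixed bundles form a single $\BT$--orbit. Choose $E$ in it, and let $e$ be its charge. Using the Weyl group, we may assume that $\beta$ is a simple root $\alpha$. Let $L$ be the corresponding Levi subgroup and $C\subset\BT'$ its connected center. Then $E$ reduces to $L$.

\emph{Step 2: the map.} Let $t=(E,(m-e)\cdot0)\in\CU^m$. The $\BT'$--fixed locus of $\CU^m\setminus0$ is the orbit of $t$ if $m\geq e$, and it is empty otherwise. By the localization theorem and the long exact sequence for the vertex, restriction to $t$ is a map:
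$$
\psi:(M^\vee_m)_\fp\to H^*_{\BT'}(F_t)\otimes\kappa
$$
with kernel $(M_m)_\fp$. The torus $\BT'$ acts on $\BA^2$ and on the fiber at the origin of the $L$--reduction of $E$. Diagonalizing the latter action gives a homomorphism $\theta:\BT'\to\BT$. It differs from the inclusion by a homomorphism into $\alpha^\vee(\BC^*)$, because the associated $L/[L,L]$--bundle is trivial. Also $\theta$ is the identity on $C$.

Proposition \ref{prop:slice} identifies $\CU^m$ near $t$ with $H^1(\fg_E)\times\CU^{m-e}$. This is equivariant for the compact form of $\BT'$, which acts on the second factor through $\theta$. The target of $\psi$ thus becomes $M^\vee_{m-e}\otimes_{\theta^*}\kappa$. The projection to $\CU^{m-e}$ is a chart, so $\psi$ commutes with all local operators.

\emph{Step 3: differentiating along $C$.} The torus $\BT$ is isogenous to $C\times\BT_1$, where $\BT_1=\alpha^\vee(\BC^*)\times(\BC^*)^2$. The complex $\Phi_LF$ is a shifted perverse sheaf on a space where $C$ acts trivially. Such sheaves, and the isomorphisms between them, are pulled back from the $\BT_1$--equivariant category. Therefore:
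$$
M_L^\vee:=\bigoplus_mH^*_\BT(\Phi_LF)=H^*(BC)\otimes\bigoplus_mH^*_{\BT_1}(\Phi_LF)
$$
For $\xi\in\alpha^\perp=\mathrm{Lie}\,C$, let $\partial_\xi$ differentiate the first factor. By transitivity in (A), this extends the operator on $N^\vee=A[p]$ which differentiates the coefficients with respect to $a$.

Both $\BT'$ and $\theta(\BT')$ contain $C$. So the localization theorem allows us to replace $M^\vee$ by $M_L^\vee$ in the source and the target of $\psi$, and $\partial_\xi$ acts on both. The local homeomorphism of Step 2 intertwines the local actions of $C$. Hence it preserves attracting sets and induces an isomorphism of the sheaves $\Phi_LF$. On $M^\vee_L$, the map $\psi$ is restriction to $t$, followed by this isomorphism, followed by multiplication by the Euler class of the repelling part of $H^1(\fg_E)$. The first two maps commute with $\partial_\xi$. The Euler class is a non-zero element of $\kappa$ independent of $m$. After dividing by it, we have $[\partial_\xi,\psi]=0$.

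\emph{Step 4: conclusion.} By Lemma \ref{lem:virasoro}, $\psi$ commutes with $L_n$ for $n\neq0$, hence for all $n$. Formula \eqref{eqn:virasoro} gives:
$$
[\partial_\xi,L_n]=-P_n(\xi)
$$
So the operators $P_n(\xi)$ with $\xi\in\alpha^\perp$ act on the source and the target, and commute with $\psi$. The same then holds for $L_n^\perp$ and for $L_n^\alpha=L_n-L_n^\perp$. By (B), $\psi$ commutes with $\CW$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $u\in\CW$ have index $n$ and degree $d$. Suppose that $\omega$ is a local operator of the same index and degree, such that $\delta=u-\omega$ vanishes on all levels below $k$. To start the induction, take $k=0$ and $\omega=0$. We claim that:
\begin{equation}\label{eqn:claim}
\delta(M_k^\vee)\subset M_{k-n}
\end{equation}
As $M$ is free, it is enough to check this at each prime $\fp$ of height one.

Let $\fp=(\e_1)$ or $(\e_2)$. By Lemma \ref{lem:heisenberg} and (B), $\delta$ is a normally ordered expression in the $P$'s with coefficients in $A$. Since it vanishes below level $k$, the annihilation operators in each of its terms have total index at least $k$. So it maps $N_k^\vee$ into $N_{k-n}$, and we conclude by \eqref{eqn:epsilon}.

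For any other $\fp$, either $M_\fp=M_\fp^\vee$ or Lemma \ref{lem:specialization} applies. In the latter case, $\psi\delta=\delta\psi$ vanishes at level $k$, because $\psi$ lowers the level. So $\delta(M_k^\vee)$ lies in $\ker\psi=M_\fp$. This proves \eqref{eqn:claim}.

Since $\delta$ commutes with $\mathsf W$, its restriction to level $k$ is an element of \eqref{eqn:kernel} for the model $\CU^{k+j}$. Enumerate the types compatibly with their order. Add this element to $\omega$ at the step where $\CU^{k+j}$ is reached, and extend by Lemma \ref{lem:extend}. The new local operator agrees with $\omega$ on the earlier types, and with $u$ on all levels up to $k$. In the limit we obtain a local operator which acts as $u$. It is unique by Proposition \ref{prop:nat}(2).

Conversely, suppose that a local operator vanishes below level $k$. By Proposition \ref{prop:nat}, it acts at level $k$ by an element of $\Hom_A(M_k^\vee,M_{k-n})^{\mathsf W}$. The eigenvalues of the $W_0^{(i)}$ on $\vac$ generate $A^{\mathsf W}$ over $R$. So by (C), this element is the action of an $R$--linear combination of monomials \eqref{eqn:monomials} whose positive modes have total index $k$. Subtracting these successively expresses the operator as an element of $\CW$. The statement about odd degrees is part of Proposition \ref{prop:nat}.
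\end{proof}

\section{Computing the commutators}\label{sec:comm}

\subsection{} For $u\in\CW$ of index $n$, let $u^x:F_j\to F_{j+n}$ be the local operator of Theorem \ref{thm:local}. By uniqueness, the operator for $j+1$ is the push-forward from $Y_1$ of the operator for $j$. For the same reason $(uv)^x=u^xv^x$, and the elements of $R$ act by the characteristic classes of the tangent space at $x$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $Y=\CM_{c+j}\times S$ with $j$ large. The map $(E,Z,x)\mapsto(E,Z+jx,x)$ identifies $\CM_c\times S$ with $Y_j$. Thus $u^x$ induces a map:
$$
\IH^*(\CM_c\times S)\longrightarrow\IH^{*+2(d-nh)}(\CM_{c-n}\times S)
$$
which is independent of $j$. It is $H^*(S)$--linear because it comes from a morphism of complexes. We define the operator $u$ by precomposing it with pull-back from $\CM_c$. Then $(uv)^x=u^xv^x$ is relation \eqref{eqn:product}.

To prove \eqref{eqn:commutator}, let $v$ have index $n'$ and consider families with two marks. Subtracting $j'x'$ from the cycle and forgetting $x'$, we obtain a natural operator $u^x:F_{j,j'}\to F_{j+n,j'}$. We define $v^{x'}$ similarly. The locus $i:\{x=x'\}\hookrightarrow Y$ is a regular family with one mark, and $i^*F_{j,j'}=F_{j+j'}$. Locally $Y$ is the product of this locus with $\BC^2$, so there is a natural Thom class $i_*\BC\to\BC[4]$. Let $\Delta_*\{u,v\}$ be the natural operator:
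$$
F_{j,j'}\longrightarrow i_*F_{j+j'}\xrightarrow{\ \{u,v\}^x\ }i_*F_{j+j'+n+n'}\xrightarrow{\ \text{Thom}\ }F_{j+n,j'+n'}
$$
where we omit the shifts. We claim that:
\begin{equation}\label{eqn:universal}
u^xv^{x'}-v^{x'}u^x=\Delta_*\{u,v\}
\end{equation}
By Proposition \ref{prop:nat}(2), it is enough to check this on the equivariant cohomology of the models.

If $x$ and $x'$ belong to different factors of a model, then $u^x$ and $v^{x'}$ act on different tensor factors, by locality. Both sides of \eqref{eqn:universal} vanish.

If they belong to the same factor $\CU^m\times\BA^2$, then restriction to $x'=0$ is an isomorphism on equivariant cohomology. It turns $u^x$ and $v^{x'}$ into $u$ and $v$, and the Thom class into $\e_1\e_2$. So \eqref{eqn:universal} becomes $uv-vu=\e_1\e_2\{u,v\}$, which is the definition of the bracket.

Evaluating \eqref{eqn:universal} on $\CM_{c+j+j'}\times S\times S$ gives \eqref{eqn:commutator}.
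\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(a) Formula \eqref{eqn:virasoro} and the identity $12(\rho,\rho)=h\dim\fg$ give:
$$
\{L_n,L_{n'}\}=(n-n')L_{n+n'}+\delta_{n+n',0}\,\frac{n^3-n}{12}\Big(\ell\,\e_1\e_2+h\dim\fg\cdot\e^2\Big)
$$
Integrating over $S$ yields the Virasoro relations with central charge \eqref{eqn:central}.

The operator $L_0(1)$ comes from an endomorphism of degree $0$ of the intersection complex of $\CM_c$, so it can be computed on the locus $\{Z=0\}$. There, $L_0^x$ is multiplication by the characteristic class which corresponds to the eigenvalue of $L_0$ on $\vac$:
$$
-\frac{(a,a)}2+\frac{\e^2(\rho,\rho)}2=\frac{c_2(\ad E)}{2h}+\frac{h\dim\fg}{24}\,c_1(S)^2
$$
Hence $L_0(1)=c+h\dim\fg\cdot K_S^2/24$, as claimed.

(b) The class $W_n^{(i)}1_c$ has cohomological degree $2(d_i-nh)$. For $n>0$ this is negative unless $n=1$ and $i=\ell$, in which case it is zero. So $W_1^{(\ell)}1_c$ is determined by its values at the points of $\CM_{c-1}\times S$ with $Z=0$. Inside $\CM_c\times S$, these points all have the model $\CU^1$. The value is therefore the constant obtained by applying $W_1^{(\ell)}$ to $1\in M_1^\vee$. It is non-zero by (C), because the other $W_1^{(i)}$ annihilate this class.

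(c) A surface with $K_S^2>0$ has $\chi_{\mathrm{top}}(S)>0$, so $\mathbf c>1$. By (a) and Bogomolov's inequality, $L_0(1)$ is diagonalizable with a discrete set of positive eigenvalues. Thus $\IH_\CM$ has an ascending filtration whose quotients are highest weight modules. Virasoro Verma modules with $\mathbf c>1$ and positive highest weight are irreducible \cite[Lecture 8]{KR}. So all these quotients are Verma modules, and freeness follows.
\end{proof}

\end{document}
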